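\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amssymb,mathtools,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ind}[1]{\mathds{1}_{#1}}
\newcommand{\mass}{\mathsf m}
\newcommand{\odd}{\text{ odd}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Endpoint estimates over cross-polytopes]{Endpoint estimates for discrete maximal functions over high-dimensional cross-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $1\le p\le 2$ we bound the weak type $(p,p)$ norm of the full discrete maximal operator over cross-polytopes in $\ZZ^d$ by $C\log(2+\min\{d,1/(p-1)\})$. This gives a weak type $(1,1)$ constant $O(\log d)$ and a dimension-free inequality of $L\log\log L$ type. It also gives the dimension-free $\ell^p(\ZZ^d)$ bounds, for all $p>1$ and all radii, conjectured by Kosz, Niksi\'nski, and Wr\'obel. For dyadic radii we prove a dimension-free weak type $(1,1)$ inequality. The same results hold on $\RR^d$.
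\end{abstract}

\subjclass[2020]{42B25}
\keywords{discrete cross-polytopes, dimension-free estimates, weak type inequality, discrete maximal function}
\maketitle

\section{Introduction}

\subsection{Statement of the results}

Write $|x|_1=|x_1|+\dots+|x_d|$ and, for integers $n\ge0$, put
\[
B_n\coloneqq\{x\in\ZZ^d:|x|_1\le n\},\qquad S_n\coloneqq\{x\in\ZZ^d:|x|_1=n\}.
\]
We study the operators
\[
M_nf\coloneqq|B_n|^{-1}\ind{B_n}*f,\qquad M_*f\coloneqq\sup_{n\ge0}|M_nf|.
\]
Their continuous counterparts, the averages over $\{x\in\RR^d:|x|_1\le r\}$ and their maximal function, are denoted by $\mathcal M_r$ and $\mathcal M_*$.

Kosz, Niksi\'nski, and Wr\'obel \cite{KNW} conjectured that $M_*$ is bounded on $\ell^p(\ZZ^d)$ uniformly in $d$ for every $p>1$. Our main theorem is a stronger statement, which extends to the endpoint $p=1$.

\begin{theorem}\label{T1}
There is a universal constant $C$ such that for all $d\in\NN$ and $p\in[1,2]$ we have
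\[
\|M_*\|_{\ell^p\to\ell^{p,\infty}}+\|\mathcal M_*\|_{L^p\to L^{p,\infty}}\le C\log\Big(2+\min\Big\{d,\frac1{p-1}\Big\}\Big).
\]
In particular, both weak type $(1,1)$ norms are $O(\log(2+d))$.
\end{theorem}

\begin{corollary}\label{C1}
For every $p\in(1,\infty]$ there is a constant $C(p)$ such that
\[
\|M_*f\|_{\ell^p(\ZZ^d)}\le C(p)\|f\|_{\ell^p(\ZZ^d)}\qquad\text{for all }d\in\NN.
\]
Moreover, if $\lambda>0$, $K\ge20$, and $|f|\le K\lambda$, then with a universal constant $C$ we have
\[
|\{M_*f>\lambda\}|\le C\log\log K\,\frac{\|f\|_{\ell^1(\ZZ^d)}}{\lambda}.
\]
\end{corollary}

For dyadic radii there is no loss at the endpoint.

\begin{theorem}\label{T2}
The operators $\sup_{j\ge0}|M_{2^j}f|$ and $\sup_{j\in\ZZ}|\mathcal M_{2^j}f|$ are of weak type $(1,1)$ with a constant independent of $d$.
\end{theorem}

\begin{remark}
We do not prove a dimension-free weak type $(1,1)$ inequality for the full operators $M_*$ and $\mathcal M_*$. We do not know whether the factor $\log d$ is needed.
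\end{remark}

\subsection{Historical background and related results}

M\"uller \cite{Mu} bounded $\mathcal M_*$ on $L^p(\RR^d)$, $p>1$, independently of $d$. On $\ZZ^d$, the paper \cite{KNW} covers radii $n\gtrsim d^{3/2}$ for $p>1$, and radii $n\le d^{1-\varepsilon}$ as well as dyadic radii for $p\ge2$. See \cite{Ni} for related results on $1$-symmetric bodies. The full discrete $\ell^p$ problem was recently solved for Euclidean balls by Hormozi, Niksi\'nski, and Wr\'obel \cite{HNW} and by Jin and Su \cite{JS}, and for cubes by Mirek, Szarek, and Wr\'obel \cite{MSW}.

For $p=1$, the best bounds for $\mathcal M_*$ that we know of in the literature are those valid for every norm. These are $O(d\log d)$ for all radii, due to Stein and Str\"omberg \cite{StSt}, and $O(\log d)$ for dyadic radii, due to Men\'arguez and Soria; see \cite{NT}. Theorems~\ref{T1} and~\ref{T2} replace them by $O(\log d)$ and $O(1)$. The shape of the body matters here, since for cubes the constant is unbounded \cite{Al}, and in fact at least $cd^{1/4}$ \cite{IS}.

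In the continuous Euclidean setting, Spector and Stockdale \cite{SS} obtained $O(\log d)$ for the heat maximal operator and $O(\sqrt d\log d)$ for balls. The more recent preprint \cite{LDT} proves a dimension-free weak type $(1,1)$ estimate for the heat maximal operator with $1\le t\le2$, and compares ball averages with heat averages. We use neither result.

\subsection{Structure of the article and our methodology}

The natural model for $M_n$ is convolution with a product of two-sided geometric distributions. These convolutions form a Markov evolution. In Section~\ref{S2} we prove maximal estimates for this evolution in the presence of source terms. The sweeping of mass used there is a time-dependent form of partial balayage. The use of balayage and of a logarithmic number of time frequencies for such estimates goes back to \cite{OSS,SS}. The chaining argument is of Rademacher--Menshov type.

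Dominating $M_n$ by the model pointwise would cost a factor $\sqrt{\min\{n,d\}}$. The main new step avoids this loss. In Section~\ref{S3} we show that the spheres $S_n$ satisfy a heat-like equation with memory. In Section~\ref{S4} we average them against a positive \emph{band-limited} kernel, chosen so that the average $Y$ dominates the balls up to a constant. Band-limitedness makes the memory terms small. As a result, $\log(1+Y)$ has energy $O(\|f\|_1)$ and, after a harmless correction, solves the model equation with admissible sources. Passing to the logarithm is a device of Moser.

Section~\ref{S5} replaces $\log d$ by $\log\log K$ for functions bounded by $K$. Here we follow the idea of \cite{HNW} of approximating a ball multiplier by product multipliers through Cauchy's formula, and we use the lattice point count of \cite{KNW}. Section~\ref{S6} completes the proofs by means of the localization theorem of Naor and Tao \cite{NT}.

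\subsection{Notation}

We write $X\lesssim Y$ if $X\le CY$ with a universal constant $C$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Other dependencies are shown by subscripts. We put $\jb s\coloneqq1+|s|$ and $D_yu\coloneqq u(\cdot+y)-u$. Convolution operators are identified with their multipliers, which are functions of $\xi\in(\RR/\ZZ)^d$. We set
\[
\lambda_i\coloneqq\sin^2(\pi\xi_i),\qquad h(z)\coloneqq\frac{1+z}{1-z}.
\]
The symbol $\Av_k$ denotes the average over $y\in\{\pm ke_1,\dots,\pm ke_d\}$, and
\[
L_k\coloneqq-\Av_kD_y=\frac2d\sum_{i=1}^d\sin^2(\pi k\xi_i).
\]

\section{Geometric averages with sources}\label{S2}

For real $\sigma\le\sigma'$ define
\[
P_\sigma\coloneqq\prod_{i=1}^d\frac1{1+e^\sigma\lambda_i},\qquad
A_\sigma\coloneqq\sum_{i=1}^d\frac{e^\sigma\lambda_i}{1+e^\sigma\lambda_i},\qquad
P_{\sigma,\sigma'}\coloneqq\frac{P_{\sigma'}}{P_\sigma}=\exp\Big(-\int_\sigma^{\sigma'}A_s\,ds\Big).
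\]
If $e^\sigma=4z/(1-z)^2$ with $z\in(0,1)$, then $P_\sigma$ is convolution with the probability $h(z)^{-d}z^{|x|_1}$. The identity
\[
\frac{1+a\lambda}{1+b\lambda}=\frac ab+\Big(1-\frac ab\Big)\frac1{1+b\lambda}
\]
shows that $P_{\sigma,\sigma'}$ is also convolution with a probability. We have $A_\sigma\le A_{\sigma'}\le e^{\sigma'-\sigma}A_\sigma$. Expanding the products gives $1-P_\sigma\le A_\sigma$ and $P_{\sigma,\sigma'}\le(1+(e^{\sigma'-\sigma}-1)A_\sigma)^{-1}$. Hence
\begin{equation}\label{eq:P}
P_{\sigma,\sigma'}A_\sigma\le(e^{\sigma'-\sigma}-1)^{-1},\qquad P_{\sigma,\sigma'}(1-P_\sigma)\le2e^{\sigma-\sigma'}.
\end{equation}

\begin{proposition}\label{P:lin}
Suppose that $\partial_\sigma u+A_\sigma u=\phi+A_\sigma^{1/2}F$ on $I=[\sigma_0,\sigma_1]$, and put
\[
\mass\coloneqq\|u(\sigma_0)\|_1+\int_I\big(\|\phi\|_1+\|F\|_2^2\big)\,d\sigma.
\]
\begin{enumerate}
\item[(a)] If $\Sigma\subseteq I$ is $\frac12$-separated, then $|\{\max_\Sigma|u|>1\}|\lesssim\mass$.
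\item[(b)] If $\tau=2^R$ with an integer $R\ge0$, then $|\{\max_{I\cap\tau^{-1}\ZZ}|u|>1\}|\lesssim\log(2\tau)\,\mass$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, the level $1$ may be replaced by any constant. Extend $\phi$ and $F$ by zero. Duhamel's formula gives $|u|\le u^++|w|$, where for $\sigma\ge\sigma_0$
\[
u^+(\sigma)\coloneqq P_{\sigma_0,\sigma}|u(\sigma_0)|+\int_{\sigma_0}^\sigma P_{s,\sigma}|\phi(s)|\,ds,\qquad
w(\sigma)\coloneqq\int_{\sigma_0}^\sigma P_{s,\sigma}A_s^{1/2}F(s)\,ds.
\]
Both functions are set equal to zero for $\sigma<\sigma_0$.

\smallskip\noindent{\bf 1) Separated times.}
Let $s_1<s_2<\dots$ be $\frac12$-separated. We can write $u^+(s_k)=\sum_{j\le k}P_{s_j,s_k}\phi_j$ with $\phi_j\ge0$ and $\sum_j\|\phi_j\|_1\le\mass$. Starting from $\tilde m_1\coloneqq\phi_1$, define
\[
\psi_k\coloneqq\min\Big\{\tilde m_k,\,1-\sum_{j<k}\psi_j\Big\},\qquad m_k\coloneqq\tilde m_k-\psi_k,\qquad \tilde m_{k+1}\coloneqq P_{s_k,s_{k+1}}m_k+\phi_{k+1}.
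\]
By induction, $u^+(s_k)=m_k+\sum_{j\le k}P_{s_j,s_k}\psi_j$. The function $\Psi\coloneqq\sum_j\psi_j$ satisfies $0\le\Psi\le1$ and $\|\Psi\|_1\le\mass$. Every $m_k$ is supported in $\{\Psi=1\}$, which has at most $\mass$ points. Outside this set,
\[
u^+(s_k)=P_{s_k}\Big(\sum_{j\le k}\psi_j\Big)+\sum_{j\le k}P_{s_j,s_k}(1-P_{s_j})\psi_j.
\]
The first term is at most $1$. By \eqref{eq:P} and Young's inequality, the squares of the $\ell^2$ norms of the second term sum over $k$ to $O(\sum_j\|\psi_j\|_2^2)=O(\mass)$. Thus
\begin{equation}\label{eq:lac}
|\{\sup_ku^+(s_k)>2\}|\lesssim\mass.
\end{equation}
Next, $\int_{-\infty}^\sigma P_{s,\sigma}A_s\,ds\le1$, so \eqref{eq:P} gives $\int_{-\infty}^\sigma e^{(\sigma-s)/2}P_{s,\sigma}^2A_s\,ds\lesssim1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:w}
\|w(\sigma)\|_2^2\lesssim\int_{-\infty}^\sigma e^{(s-\sigma)/2}\|F(s)\|_2^2\,ds.
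\end{equation}
Summing \eqref{eq:w} over $\sigma\in\Sigma$ and using \eqref{eq:lac} proves (a).

\smallskip\noindent{\bf 2) Energy on the grid.}
Put $v_i\coloneqq\min\{u^+(i/\tau),3\}$, $w_i\coloneqq w(i/\tau)$, $P^{i,j}\coloneqq P_{i/\tau,j/\tau}$, and $q_i\coloneqq1-P^{i,i+1}$. Then $q_i\approx q_j$ for $|i-j|\le\tau$, and $1-P^{i,i+k}\lesssim\min\{1,kq_i\}$ for $0\le k\le\tau$. Concavity gives $v_j\ge P^{i,j}v_i$ for $j\ge i$. Therefore
\[
\|v_{i+1}\|_2^2-\|P^{i,i+1}v_i\|_2^2\le6\big(\|v_{i+1}\|_1-\|v_i\|_1\big).
\]
Since $q_i\le1-(P^{i,i+1})^2$, telescoping yields
\begin{equation}\label{eq:ven}
\sum_i\langle q_iv_i,v_i\rangle\le6\mass.
\end{equation}
For $\xi\ne0$ we have $\widehat w_{i+1}=(1-q_i)\widehat w_i+q_i^{1/2}\Phi_i$, where $|\Phi_i|^2\le\int_{i/\tau}^{(i+1)/\tau}|\widehat F|^2\,ds$. By convexity, $|\widehat w_{i+1}|^2\le(1-q_i)|\widehat w_i|^2+|\Phi_i|^2$. Hence
\begin{equation}\label{eq:wen}
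\sum_i\big(q_i|\widehat w_i|^2+q_i^{-1}|\widehat w_{i+1}-\widehat w_i|^2\big)\lesssim\int|\widehat F|^2\,ds.
\end{equation}

For $0\le r\le R$, and with $j^*\coloneqq\tau\lceil j/\tau\rceil$, set
\begin{gather*}
\Delta_{i,k}\coloneqq|(1-P^{i,i+k})v_i|+|w_{i+k}-w_i|,\qquad G_r^2\coloneqq4^{-r}\sum_i\sum_{k=1}^{2^r}\Delta_{i,k}^2,\\
G_*^2\coloneqq\tau^{-1}\sum_j\big(|(1-P^{j,j^*})v_j|+|w_j|\big)^2.
\end{gather*}
We claim that $\|G_*\|_2^2+\sum_r\|G_r\|_2^2\lesssim\mass$, and verify this by Plancherel's theorem. The terms with $v$ are controlled by \eqref{eq:ven}, because $\sum_{r\ge0}2^{-r}\min\{1,2^rq\}^2\lesssim q$. The term with $w$ in $G_*$ is controlled by \eqref{eq:w}. In $G_r$, expand $\widehat w_{i+k}-\widehat w_i$ into single steps if $2^rq_i\le1$, and use the triangle inequality otherwise. The contribution at $\xi$ is at most a constant times
\[
2^r\sum_{j:\,2^rq_j\lesssim1}|\widehat w_{j+1}-\widehat w_j|^2+2^{-r}\sum_{j:\,2^rq_j\gtrsim1}|\widehat w_j|^2.
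\]
The sum of these expressions over $r$ is controlled by \eqref{eq:wen}. This proves the claim.

\smallskip\noindent{\bf 3) Chaining.}
We have $v_i+|w_i|\le v_{i+k}+|w_{i+k}|+\Delta_{i,k}$. Apply this along the sequence $i_0=i$, $i_{r+1}=i_r+k_r$, $0\le r\le R$, where the $k_r$ are independent and uniformly distributed in $\{1,\dots,2^r\}$. The variable $i_r$ takes each value with probability at most $2^{1-r}$, so $\mathbb E\,\Delta_{i_r,k_r}\le\sqrt2\,G_r$. At $j=i_{R+1}$ use $v_j\le v_{j^*}+|(1-P^{j,j^*})v_j|$. We obtain
\[
\sup_i\,(v_i+|w_i|)\le\sup_{k\in\ZZ}u^+(k)+G_*+\sqrt2\sum_{r=0}^RG_r.
\]
By \eqref{eq:lac} and the claim, the right-hand side is less than $3$ outside a set of size $O((R+1)\mass)$. At such points $v_i=u^+(i/\tau)$ for all $i$, and (b) follows.
\end{proof}

Take $u(\sigma)=P_\sigma|f|$ in (b) and let $I$ increase to $\RR$. For $P^\tau_*f\coloneqq\sup_{j\in\ZZ}P_{j/\tau}|f|$ this gives
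\begin{equation}\label{eq:grid}
|\{P_*^\tau f>1\}|\lesssim\log(2\tau)\|f\|_1.
\end{equation}

\section{A recurrence for the spheres}\label{S3}

For $|z|<1$ we have
\begin{equation}\label{eq:gen}
\sum_{n\ge0}z^n\widehat{\ind{S_n}}(\xi)=\prod_{i=1}^d\frac{1-z^2}{(1-ze^{2\pi\mathrm i\xi_i})(1-ze^{-2\pi\mathrm i\xi_i})}.
\end{equation}
Taking the logarithmic derivative and comparing coefficients gives
\begin{equation}\label{eq:rec0}
n\ind{S_n}=2d\sum_{k=1}^n(\ind{k\odd}-L_k)\ind{S_{n-k}}.
\end{equation}
To normalize this identity we introduce
\[
J_n\coloneqq\int_0^1z^n\,d\big(-h(z)^{-d}\big),\qquad t_n\coloneqq d\log\Big(1+\frac nd\Big),\qquad z(n)\coloneqq\frac n{d+\sqrt{d^2+n^2}}.
\]
The function $z(n)$ is considered for all real $n\ge0$. It satisfies $1/z(n)-z(n)=2d/n$ and $\frac n{n+2d}\le z(n)\le\frac n{n+d}$.

We have $J_0=1$. Since $h'/h=2/(1-z^2)$, integration by parts gives $J_{n-1}-J_{n+1}=2dJ_n/n$ for $n\ge1$. The moments $J_n$ are log-convex, so $r_n\coloneqq J_{n+1}/J_n$ increases. Thus $1/r_n-r_n\le2d/n\le1/r_{n-1}-r_{n-1}$, and consequently
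\begin{equation}\label{eq:J}
z(n)\le\frac{J_{n+1}}{J_n}\le z(n+1),\qquad J_n\le e^{-(t_n-t_m)/2}J_m\quad(m\le n).
\end{equation}
The last bound follows from $t_{n+1}-t_n\le\frac d{n+d}\le2(1-z(n+1))$.

For $m\ge0$ and $k\ge1$ put
\[
b_{m,k}\coloneqq\frac{J_{m+k-1}-J_{m+k+1}}{J_m}=\frac{2d}{m+k}\frac{J_{m+k}}{J_m},\qquad
\delta_{m,k}\coloneqq t_{m+k}-t_m,\qquad
\mu_m\coloneqq\sum_{k\odd}b_{m,k}\delta_{m,k}.
\]
Telescoping and \eqref{eq:J} give
\begin{equation}\label{eq:b}
\sum_{k\odd}b_{m,k}=1,\qquad\sum_{k:\,\delta_{m,k}\ge s}b_{m,k}\lesssim e^{-s/2},\qquad\sum_{k\odd,\ \delta_{m,k}\ge1/6}b_{m,k}\ge e^{-2}.
\end{equation}
For the last inequality, let $k$ be the largest odd integer not exceeding $\ell\coloneqq1+m/d$. Then $\delta_{m,k}\ge k/(2\ell)\ge1/6$ and $J_{m+k-1}/J_m\ge(\frac{\ell-1}{\ell+1})^{\ell-1}\ge e^{-2}$. In particular, \eqref{eq:b} shows that $\mu_m\approx1$.

Given $f\ge0$, set $u_m\coloneqq J_m\ind{S_m}*f$. Then $u_0=f$, and \eqref{eq:rec0} becomes
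\begin{equation}\label{eq:rec}
u_n=\sum_{k=1}^nb_{n-k,k}(\ind{k\odd}-L_k)u_{n-k},\qquad n\ge1.
\end{equation}
Consider the Markov chain which starts at $0$ and jumps from $m$ to $m+k$, for odd $k$, with probability $b_{m,k}$. Summing \eqref{eq:rec} over $\ZZ^d$ shows that this chain visits $m$ with probability $J_m|S_m|$. By the last part of \eqref{eq:b},
\begin{equation}\label{eq:visit}
\sum_{m:\,t_m\in[t,t+1]}\|u_m\|_1\lesssim\|f\|_1,\qquad t\in\RR.
\end{equation}
The chain leaves $[0,n]$ exactly once, and from $m\le n$ it does so with probability $J_n/J_m$ or $J_{n+1}/J_m$. Hence
\begin{equation}\label{eq:ball}
J_{n+1}|B_n|\le1\le J_n|B_n|.
\end{equation}

We next freeze the coefficients at a time $t>0$. Define the following functions of $t$:
\begin{gather*}
N\coloneqq\min\{t,d\},\qquad\ell\coloneqq e^{t/d},\qquad z\coloneqq z(d(\ell-1)),\qquad\delta_k\coloneqq k/\ell,\\
\mu\coloneqq\sum_{k\odd}(1-z^2)z^{k-1}\delta_k,\qquad a_k\coloneqq(1-z^2)z^{k-1}/\mu.
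\end{gather*}
We have $1/\ell\le1-z\le2/(\ell+1)$. It follows that $\mu\approx1$ and
\begin{equation}\label{eq:a}
a_k\lesssim\ell^{-1}e^{-\delta_k}\quad\text{for all }k,\qquad a_k\gtrsim\ell^{-1}\quad\text{for }k\le\ell.
\end{equation}

\begin{lemma}\label{L:freeze}
Suppose that $N$ exceeds a sufficiently large universal constant and that $|t_m-t|\le N^{1/6}$. If $\delta_k\le N^{1/6}$, then
\[
b_{m,k}=\mu_ma_k\big(1+O(N^{-2/3})\big),\qquad\delta_{m,k}=\delta_k+O(N^{-2/3}).
\]
If $\delta_k>N^{1/6}$, then $\delta_{m,k}\gtrsim N^{1/6}$.
\end{lemma}

\begin{proof}
Put $n\coloneqq d(\ell-1)\approx\ell N$ and let $\delta_k\le N^{1/6}$. For $j\in[m,m+k]$ we have $|j-n|\lesssim\ell N^{1/6}$. Thus $j/n$ and $(d+j)/(d\ell)$ are both $1+O(N^{-5/6})$. The estimate for $\delta_{m,k}=\int_m^{m+k}\frac{d}{d+j}\,dj$ follows, and monotonicity in $k$ gives the last assertion.

The derivative of $\log z(j)$ is $d/(j\sqrt{d^2+j^2})\approx1/(n\ell)$, so $\log z(j)=\log z+O(N^{-5/6}/\ell)$. By \eqref{eq:J} and $2d/n=(1-z^2)/z$ we obtain
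\[
b_{m,k}=(1-z^2)z^{k-1}\big(1+O(N^{-2/3})\big).
\]
By \eqref{eq:b} and \eqref{eq:a}, the terms with $\delta_k>N^{1/6}$ contribute $O(e^{-cN^{1/6}})$ to $\mu_m$ and to $\mu$. Hence $\mu_m=\mu(1+O(N^{-2/3}))$.
\end{proof}

\section{Integrable functions -- an energy estimate}\label{S4}

By a \emph{window} we mean a set of integers $[n_0,n_1]\cap\ZZ$ with integer endpoints $1\le n_0\le n_1\le d^3n_0$. This section proves the following result.

\begin{proposition}\label{P:win}
For every window and every nonnegative $f\in\ell^1(\ZZ^d)$ we have
\[
\Big|\Big\{\max_{n_0\le n\le n_1}M_nf>1\Big\}\Big|\lesssim\log\big(2+\min\{n_1,d\}\big)\|f\|_1.
\]
If the maximum is restricted to powers of $2$, the logarithm can be omitted.
\end{proposition}

Let $N_0$ be a large universal constant. For $d\le2N_0$ the proposition follows from the Vitali covering lemma. For $d>2N_0$ only boundedly many radii satisfy $t_n<N_0$, and each $M_n$ is a contraction on $\ell^1$. We may therefore assume that $N\ge N_0$ on $I\coloneqq[t_{n_0},t_{n_1}+1]$. Since $|I|\le3d\log d+1$, we have
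\begin{equation}\label{eq:I}
\int_IN^{-4/3}\,dt\lesssim1.
\end{equation}
Put $\mass\coloneqq\|f\|_1>0$. A large parameter $W\ge1$ will be fixed later. Until then, constants depend on $W$ only where this is indicated. A function $\mathsf n(t,x)$ is called \emph{negligible} if $\|\mathsf n(t)\|_1\lesssim_WN^{-4/3}\mass$ for $t\in I$. A dot denotes $\partial_t$.

\subsection*{Band-limited averages}
Let
\[
\kappa(s)\coloneqq c\int_{-20}^{20}\Big(\frac{\sin((s-r)/10)}{s-r}\Big)^{10}dr,\qquad\kappa_W(s)\coloneqq W^{-1}\kappa(s/W),
\]
with $c$ chosen so that $\int\kappa=1$. Then $\kappa(s)\approx\jb s^{-10}$ and $|\kappa'|\lesssim\kappa$. The Fourier transform $\int\kappa(s)e^{-\mathrm i\omega s}ds$ vanishes for $|\omega|>1$. Moreover,
\begin{equation}\label{eq:kappa}
\kappa_W(t-s)\lesssim\jb{s/W}^{10}\kappa_W(t),\qquad|\kappa_W'|\lesssim\kappa_W/W.
\end{equation}
For $t\in\RR$ define
\[
Y(t)\coloneqq\sum_{m\ge0}\mu_m\kappa_W(t-t_m)u_m,\qquad v\coloneqq1+Y,\qquad g\coloneqq\log v.
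\]
By \eqref{eq:ball} and \eqref{eq:J},
\begin{equation}\label{eq:dom}
M_nf\le\sum_{m\le n}\frac{J_n}{J_m}u_m\lesssim_WY(t)\qquad\text{whenever }|t-t_n|\le1.
\end{equation}
By \eqref{eq:visit} and \eqref{eq:kappa}, for all $t\in\RR$,
\begin{equation}\label{eq:crude}
|\dot g|\lesssim W^{-1}Y/v,\qquad\|Y(t)\|_1+\|g(t)\|_2^2+\|\dot g(t)\|_2^2\lesssim\mass.
\end{equation}

We measure spatial regularity by means of the generator from Section~\ref{S2}. For $t>0$ put $\sigma(t)\coloneqq\log(\ell^2-1)$ and
\[
\Lambda_t\coloneqq\sigma'(t)A_{\sigma(t)}=\frac2d\sum_{i=1}^d\frac{\ell^2\lambda_i}{1-\lambda_i+\ell^2\lambda_i}\approx\frac1d\sum_{i=1}^d\min\{1,\ell^2\lambda_i\}.
\]
The form $\mathcal E_t(u)\coloneqq\langle\Lambda_tu,u\rangle$ is a nonnegative combination of the quantities $\|D_yu\|_2^2$. Comparison of multipliers gives $\Lambda_t\lesssim1$, $\Lambda_t\approx\Lambda_{t'}$ for $|t-t'|\le d$, and
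\begin{equation}\label{eq:forms}
L_k\lesssim\jb{\delta_k}^2\Lambda_t,\qquad\Lambda_t\lesssim\ell^{-1}\sum_{k\le\ell}L_k.
\end{equation}
The two quantities to be estimated are
\[
E\coloneqq\int_I\mathcal E_t(g(t))\,dt,\qquad\Theta\coloneqq\int_I\|\dot g(t)\|_2^2\,dt.
\]
Both are finite by \eqref{eq:crude}. Although $g$ is not band-limited, it inherits a Bernstein inequality from $Y$.

\begin{lemma}\label{L:bern}
We have
\[
\int_I\mathcal E_t(\dot g(t))\,dt\lesssim W^{-2}E+\mass,\qquad\int_I\|\ddot g(t)\|_2^2\,dt\lesssim W^{-2}\Theta+\mass.
\]
\end{lemma}

\begin{proof}
Choose a Schwartz function $\psi$ whose Fourier transform equals $\mathrm i\omega$ on $[-1,1]$, and put $\psi_W(s)\coloneqq W^{-2}\psi(s/W)$. Then $\dot v=\psi_W*v$ in the time variable, that is,
\[
\dot g(t)=\int_\RR\psi_W(s)e^{g(t-s)-g(t)}\,ds.
\]
By \eqref{eq:kappa}, the exponential is $O(\jb{s/W}^{10})$ at every point of $\ZZ^d$. Hence, for $D=D_y$ or $D=\partial_t$,
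\[
|D\dot g(t)|\lesssim W^{-2}\int_\RR\jb{s/W}^{-4}\big(|Dg(t-s)|+|Dg(t)|\big)\,ds.
\]
It remains to apply the Cauchy--Schwarz inequality together with
\[
\int_I\mathcal E_t(g(t-s))\,dt\lesssim E+\jb s^2\mass,\qquad\int_I\|\dot g(t-s)\|_2^2\,dt\lesssim\Theta+\jb s\mass.
\]
To see these bounds, use \eqref{eq:crude} where $t-s\notin I$. In the first one, use $\Lambda_t\approx\Lambda_{t-s}$ on the rest of $I$ if $|s|\le d$, and use \eqref{eq:crude} with $|I|\lesssim s^2$ if $|s|>d$.
\end{proof}

Set
\[
\theta(t)\coloneqq\int_0^\infty e^{-s/2}|\dot g(t-s)|^2\,ds,\qquad\mathcal D(\varrho)\coloneqq\varrho-1-\log\varrho\ge0.
\]
Then $\int_I\|\theta\|_1\,dt\lesssim\Theta+\mass$. For $s\ge0$ the increment $\Delta_s\coloneqq g(t-s)-g(t)$ satisfies $\Delta_s^2\le se^{s/2}\theta$ and $e^{\Delta_s}\lesssim\jb s^{10}$. Therefore
\begin{equation}\label{eq:time}
\Delta_s^2+|e^{\Delta_s}-1|^2+\mathcal D(e^{\Delta_s})\lesssim e^{3s/4}\theta.
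\end{equation}

\subsection*{The equation for $g$}
Multiply \eqref{eq:rec} by $\kappa_W(t-t_n)$ and sum over $n$. This gives the exact identity
\begin{equation}\label{eq:exact}
\partial_t(Y+X)=\kappa_W(t)f-\sum_{k\ge1}L_kZ_k,
\end{equation}
where
\begin{align*}
X&\coloneqq\sum_mu_m\sum_{k\odd}b_{m,k}\int_0^{\delta_{m,k}}\big(\kappa_W(t-t_m-s)-\kappa_W(t-t_m)\big)\,ds,\\
Z_k&\coloneqq\sum_mb_{m,k}\kappa_W(t-t_{m+k})u_m.
\end{align*}
By \eqref{eq:b} and \eqref{eq:kappa} we have $|X|\lesssim Y/W$. Put $\zeta\coloneqq X/v$ and $H\coloneqq g+\zeta$. Since $Y/v\le g$, for large $W$ we have
\begin{equation}\label{eq:H}
g/2\le H\le2g.
\end{equation}

We now freeze the coefficients in $X$ and $Z_k$. Let $Y^k,v^k,g^k$ denote $Y,v,g$ evaluated at time $t-\delta_k$. Let $Y^\flat$ be the part of $Y(t)$ coming from $|t_m-t|>N^{1/6}$. By \eqref{eq:visit}, $\|Y^\flat\|_1\lesssim_WN^{-3/2}\mass$, so $Y^\flat$ is negligible.

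Use Lemma~\ref{L:freeze} for the terms with $|t_m-t|\le N^{1/6}$ and $\delta_k\le N^{1/6}$. By \eqref{eq:b}, \eqref{eq:a}, and \eqref{eq:kappa}, all other terms, frozen or not, add up to $O(Y^\flat+e^{-cN^{1/6}}Y)$. We obtain
\begin{gather}
X=\sum_{k\odd}a_k\int_0^{\delta_k}\big(Y(t-s)-Y(t)\big)\,ds+O(N^{-2/3}Y+Y^\flat),\label{eq:X}\\
Z_k=a_k(Y^k+\eta_kv^k)+\mathsf n_k,\qquad|\eta_k|\lesssim N^{-2/3}Y^k/v^k,\label{eq:Z}
\end{gather}
where $\sum_k|\mathsf n_k|$ is negligible. Note that $\|\eta_k\|_2^2\lesssim N^{-4/3}\mass$, and that $|\eta_k|\le1/8$ if $N_0$ is large. From \eqref{eq:X}, \eqref{eq:a}, and \eqref{eq:time} we get
\begin{equation}\label{eq:zeta}
\zeta^2\le C\theta+\text{negligible}.
\end{equation}

Define
\[
\varrho_{k,y}(x)\coloneqq\frac{v^k(x+y)}{v(x)},\qquad Q_{k,y}(x)\coloneqq\mathcal D(\varrho_{k,y}(x))+\eta_k(x+y)(\varrho_{k,y}(x)-1).
\]
The identity $(1+\eta)\varrho=1+\log\varrho+\eta+\mathcal D(\varrho)+\eta(\varrho-1)$ gives
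\[
-v^{-1}L_k(Y^k+\eta_kv^k)=-L_k(g^k+\eta_k)+\Av_k(Q_{k,y}-Q_{k,0}).
\]
Since $\dot H=v^{-1}\partial_t(Y+X)-\zeta\dot g$, equations \eqref{eq:exact} and \eqref{eq:Z} yield
\begin{equation}\label{eq:main}
\dot H=\phi-\sum_ka_kL_k(g^k+\eta_k),
\end{equation}
where
\[
\phi=\sum_ka_k\Av_k(Q_{k,y}-Q_{k,0})-\zeta\dot g+\text{negligible}.
\]

\subsection*{Closing the estimate}
From $\mathcal D(\varrho)\ge(\varrho-1)^2/(2\max\{1,\varrho\})$ we get $|\varrho-1|\le2\mathcal D(\varrho)+\sqrt{2\mathcal D(\varrho)}$. Hence $|\eta(\varrho-1)|\le\frac12\mathcal D(\varrho)+2\eta^2$ whenever $|\eta|\le1/8$. Put
\[
\gamma\coloneqq\sum_ka_k\Av_k\mathcal D(\varrho_{k,y})\ge0.
\]
Its $\ell^1$ norm is $O(\mass)$ at each time, since $\mathcal D(\varrho_{k,y})\le Y^k(\cdot+y)+g$. As $\varrho_{k,0}=e^{\Delta_{\delta_k}}$, the bounds \eqref{eq:time} and \eqref{eq:zeta} give
\[
|\phi-\gamma|\le\tfrac12\gamma+C(\theta+\dot g^2)+\text{negligible}.
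\]
Sum \eqref{eq:main} over $\ZZ^d$ and integrate over $I$. The terms with $L_k$ vanish, and $\|H(t)\|_1\lesssim\mass$, so $\int_I\sum_x\phi\,dt\lesssim\mass$. Write $\Xi\coloneqq\Theta+C_W\mass$ with a sufficiently large $C_W\ge W^2$. Using \eqref{eq:I}, we conclude that
\begin{equation}\label{eq:phi}
\int_I\big(\|\gamma\|_1+\|\phi\|_1+\|\zeta\|_2^2\big)\,dt\lesssim\Xi.
\end{equation}

Next, by symmetry, $\langle L_kg,g\rangle=\Av_k\|(D_yg)_+\|_2^2$. We also have
\[
(D_yg)_+\le(\log\varrho_{k,y})_++|\Delta_{\delta_k}(\cdot+y)|,\qquad(\log\varrho)_+^2\le2\mathcal D(\varrho).
\]
Applying this for $k\le\ell$, together with \eqref{eq:forms}, \eqref{eq:a}, and \eqref{eq:time}, gives $\mathcal E_t(g)\lesssim\|\gamma\|_1+\|\theta\|_1$. Thus $E\lesssim\Xi$.

By the first inequality in \eqref{eq:forms}, we can rewrite \eqref{eq:main} as $\dot H=\phi+\Lambda_t^{1/2}F^0$, where
\[
\|F^0\|_2\lesssim\sum_ka_k\jb{\delta_k}^2\big(\mathcal E_t(g)^{1/2}+\|\Delta_{\delta_k}\|_2+\|\eta_k\|_2\big).
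\]
Consequently,
\begin{equation}\label{eq:F}
\int_I\big(\|F^0\|_2^2+\mathcal E_t(H)\big)\,dt\lesssim\Xi.
\end{equation}

Finally, pair the equation $\dot g=\phi+\Lambda_t^{1/2}F^0-\dot\zeta$ with $\dot g$, and integrate the last term by parts. The boundary terms are $O(\mass)$, so
\[
\Theta=\int_I\big(\langle\phi,\dot g\rangle+\langle F^0,\Lambda_t^{1/2}\dot g\rangle+\langle\zeta,\ddot g\rangle\big)\,dt+O(\mass).
\]
Each term is $O(\Xi/W)$. For the first this follows from \eqref{eq:phi} and $|\dot g|\lesssim1/W$. For the other two it follows from \eqref{eq:phi}, \eqref{eq:F}, and Lemma~\ref{L:bern}. Hence
\[
\Theta\le\frac CW(\Theta+C_W\mass)
\]
with $C$ independent of $W$. We now fix $W\ge2C$, large enough also for \eqref{eq:H}, and obtain $\Xi\lesssim\mass$.

\begin{proof}[Proof of Proposition~\ref{P:win}]
With $F\coloneqq F^0+\Lambda_t^{1/2}H$ we have
\[
\dot H+\Lambda_tH=\phi+\Lambda_t^{1/2}F,\qquad\|H(t_{n_0})\|_1+\int_I\big(\|\phi\|_1+\|F\|_2^2\big)\,dt\lesssim\mass.
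\]
In the variable $\sigma=\sigma(t)$ this is the equation of Proposition~\ref{P:lin}, with sources $\phi/\sigma'$ and $F/\sqrt{\sigma'}$. Their norms are unchanged by the substitution.

By \eqref{eq:dom} and \eqref{eq:H}, there is a universal $C$ such that $M_nf(x)>C$ implies $H(t,x)>1$ for all $t\in[t_n,t_n+1]$. Choose a power of two $\tau\approx\min\{n_1,d\}$ with $\tau\ge\max_IN$. Since $\sigma'\ge1/N$, the image of each interval $[t_n,t_n+1]$ under $\sigma$ meets $\tau^{-1}\ZZ$. Proposition~\ref{P:lin}(b) now gives the first assertion, after rescaling $f$.

For $n=2^j$ the points $\sigma(t_n)=\log(\frac nd(2+\frac nd))$ are $(\log2)$-separated. The second assertion therefore follows from Proposition~\ref{P:lin}(a).
\end{proof}

\section{Bounded functions -- removing the dimension}\label{S5}

\begin{proposition}\label{P:bdd}
If $K\ge20$ and $0\le f\le K$, then for every window we have
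\[
\Big|\Big\{\max_{n_0\le n\le n_1}M_nf>1\Big\}\Big|\lesssim\log\log K\,\|f\|_1.
\]
\end{proposition}

The formulas for $P_\sigma$ and $A_\sigma$ make sense for complex $\sigma$ with $|\Ima\sigma|<\pi$. We first show that near the real axis $P_\sigma$ is controlled by a grid.

\begin{lemma}\label{L:samp}
For $\tau\ge4$ there is a sublinear operator $\mathcal R$ with $\|\mathcal R\|_{2\to2}\lesssim e^{-\tau/2}$ such that
\[
|P_\sigma f|\lesssim P_*^\tau f+\mathcal Rf\qquad\text{whenever }|\Ima\sigma|\le1/\tau.
\]
\end{lemma}

\begin{proof}
For $|\Ima\sigma|\le\pi/4$ we have $|P_\sigma|\le1$ and $|A_\sigma|\le\sqrt2\Rea A_\sigma$. Thus $|\partial_\sigma P_\sigma|\le-\sqrt2\,\partial_{\Rea\sigma}|P_\sigma|$, and the integral of $|\partial_\sigma P_\sigma|$ over each horizontal line in this strip is at most $\sqrt2$. Shifting the contour shows that
\[
\beta_\omega\coloneqq\frac1{2\pi}\int_\RR\partial_\sigma P_\sigma\,e^{-\mathrm i\omega\sigma}\,d\sigma
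\]
satisfies $|\beta_\omega|\le e^{-\pi|\omega|/4}$, uniformly in $\xi$. For $|\Ima\sigma|<\pi/4$, Fourier inversion gives
\[
P_\sigma=P_0+\int_\RR\beta_\omega\frac{e^{\mathrm i\omega\sigma}-1}{\mathrm i\omega}\,d\omega.
\]
Let $\chi$ be an entire function whose Fourier transform is smooth, supported in $[-2,2]$, and equal to $1$ on $[-1,1]$. Put
\[
\mathcal Iu(\sigma)\coloneqq\sum_{j\in\ZZ}\chi(\tau\sigma-j)u(j/\tau).
\]
For $|\Ima\sigma|\le1/\tau$ we have $\sum_j|\chi(\tau\sigma-j)|\lesssim1$. By Poisson summation, $\mathcal I$ reproduces $e^{\mathrm i\omega\sigma}$ for $|\omega|\le\tau$. Hence only $|\omega|>\tau$ contributes to the difference between $P_\sigma$ and its interpolant. The lemma follows with
\[
\mathcal Rf\coloneqq\int_{|\omega|>\tau}e^{|\omega|/4}|\beta_\omega f|\,d\omega.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:bdd}]
Let $\tau$ be the least power of two exceeding $C_0\log K$, where $C_0$ is a large constant. Proposition~\ref{P:win} handles the case $d\le\tau^3$, as well as the radii $n\le\tau^3$. We may thus assume that $n_0,d\ge\tau^3$.

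If $d\le n\le n'\le n+n/d$, then \eqref{eq:ball} and \eqref{eq:J} give $|B_{n'}|/|B_n|\le z(n)^{-(n'-n+1)}\lesssim1$. Hence $M_nf\lesssim M_{n'}f$. It therefore suffices to consider a subset $\mathcal N$ of the window which contains only $O(d\log d)$ radii larger than $d$.

Fix $n\in\mathcal N$. In this proof we put $r\coloneqq z(n)$, $\ell\coloneqq1+n/d$, and $N\coloneqq\min\{n,d\}$. Then $dr\approx N$ and $1/\ell\le1-r\le2/\ell$. By \cite[Theorem~1.1]{KNW} and the symmetry of $|B_n|$ in $n$ and $d$,
\[
|B_n|\approx h(r)^dr^{-n}N^{-1/2}.
\]
Write $z=re^{\mathrm i\alpha}$. Cauchy's formula and \eqref{eq:gen} give
\begin{equation}\label{eq:cauchy}
M_n=\frac{r^{-n}}{2\pi|B_n|}\int_{-\pi}^\pi\frac{e^{-\mathrm in\alpha}}{1-z}\prod_{i=1}^d\mathsf p(z,\xi_i)\,d\alpha,
\end{equation}
where
\[
\mathsf p(z,\xi_i)\coloneqq\frac{h(ze^{2\pi\mathrm i\xi_i})+h(ze^{-2\pi\mathrm i\xi_i})}2=\frac{h(z)}{1+4z(1-z)^{-2}\lambda_i}.
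\]
Since $|1-z|^2\ge(1-r)^2(1+r\ell^2\sin^2(\alpha/2))$, we have
\begin{equation}\label{eq:hdec}
|h(re^{\mathrm i\alpha})|\le h(r)\exp\big(-cr\min\{1,\ell^2\alpha^2\}\big),\qquad|\alpha|\le\pi.
\end{equation}
We split the circle into three parts, using $\alpha_0\coloneqq1/(2\tau\ell)$.

\smallskip\noindent{\bf 1) The arc $|\alpha|\le\alpha_0$.}
Here the product in \eqref{eq:cauchy} equals $h(z)^dP_\sigma$ with $\sigma=\log(4z/(1-z)^2)$. Since $|d\sigma/d\alpha|=|h(z)|\le2\ell$, we have $|\Ima\sigma|\le1/\tau$. By \eqref{eq:hdec}, the total weight of the operators $P_\sigma$ is at most a constant times
\[
\sqrt N\,\ell\int_\RR e^{-cN\ell^2\alpha^2}\,d\alpha\lesssim1.
\]
By Lemma~\ref{L:samp}, this arc contributes $O(P_*^\tau f+\mathcal Rf)$.

\smallskip\noindent{\bf 2) The opposite arc.}
We have $\mathsf p(-z,\xi_i)=\mathsf p(z,\xi_i+\frac12)$. The same argument therefore applies, with $f$ replaced by $\tilde f(x)\coloneqq(-1)^{|x|_1}f(x)$. The contribution is $O(P_*^\tau f+\mathcal R\tilde f)$.

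\smallskip\noindent{\bf 3) The remaining part.}
If $\operatorname{dist}(\alpha,\pi\ZZ)\ge\alpha_0$, then at least one of $\alpha\pm2\pi\xi_i$ is at distance at least $\alpha_0$ from $2\pi\ZZ$. By \eqref{eq:hdec}, $|\mathsf p(z,\xi_i)|\le h(r)e^{-cr/\tau^2}$. We use this for $i\ge2$. For $i=1$, the Cauchy--Schwarz inequality and Parseval's identity give
\[
\int_{-\pi}^\pi\frac{|\mathsf p(z,\xi_1)|}{|1-z|}\,d\alpha\lesssim\ell\lesssim h(r).
\]
Thus this part of \eqref{eq:cauchy} has norm $O(\sqrt Ne^{-cN/\tau^2})$ on $\ell^2$. Since $N/\tau^2\ge\max\{\tau,N^{1/3}\}$, these norms sum over $n\in\mathcal N$ to $O(e^{-c'\tau})$.

\smallskip
Altogether, $\max_{n\in\mathcal N}M_nf\lesssim P_*^\tau f+G$, where for large $C_0$
\[
\|G\|_2^2\lesssim e^{-c\tau}\|f\|_2^2\le e^{-c\tau}K\|f\|_1\le\|f\|_1.
\]
We conclude by \eqref{eq:grid} and Chebyshev's inequality.
\end{proof}

\section{Full range of scales -- proofs of Theorems \ref{T1} and \ref{T2}}\label{S6}

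We use the following case of the localization theorem of Naor and Tao \cite[Theorem~1.2]{NT}. For every nonempty $\Omega\subseteq(0,\infty)$ and every $p\in[1,\infty)$,
\begin{equation}\label{eq:NT}
\Big\|\sup_{r\in\Omega}\mathcal M_r\Big\|_{L^p\to L^{p,\infty}}\lesssim1+\sup_{s>0}\Big\|\sup_{r\in\Omega\cap[s,ds]}\mathcal M_r\Big\|_{L^p\to L^{p,\infty}}.
\end{equation}
Their microdoubling hypothesis holds with a universal constant, because $(1+1/d)^d\le e$.

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume that $d\ge2$ and $f\ge0$. Put $\mathsf L\coloneqq\log(2+\min\{d,1/(p-1)\})$.

\smallskip\noindent{\bf 1) Windows.}
Let $T$ be the discrete maximal operator over a window. Proposition~\ref{P:win}, applied to $2f\ind{\{f>1/2\}}$, gives $|\{Tf>1\}|\lesssim\log(2+d)\|f\|_p^p$.

For $p>1$ put $K_{-1}\coloneqq1/2$, and for $j\ge0$ put $K_j\coloneqq\exp(3\cdot2^j/(p-1))$ and $f_j\coloneqq f\ind{\{K_{j-1}<f\le K_j\}}$. Then $\|f_j\|_1\lesssim e^{-2^j}\|f\|_p^p$. By Proposition~\ref{P:bdd},
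\begin{align*}
|\{Tf>1\}|&\le\sum_{j\ge0}|\{T(2^{j+2}f_j)>1\}|\\
&\lesssim\sum_{j\ge0}2^j\Big(j+\log\Big(2+\frac1{p-1}\Big)\Big)e^{-2^j}\|f\|_p^p.
\end{align*}
Combining the two estimates gives $\|T\|_{\ell^p\to\ell^{p,\infty}}\lesssim\mathsf L$.

\smallskip\noindent{\bf 2) The continuous operator.}
Take a nonnegative $F\in C_c(\RR^d)$ and a finite set of radii in $[s,ds]$. Let $f_\varepsilon(x)\coloneqq F(\varepsilon x)$ for $x\in\ZZ^d$. For small $\varepsilon$, the radii $\lfloor r/\varepsilon\rfloor$ lie in one window. Moreover,
\[
M_{\lfloor r/\varepsilon\rfloor}f_\varepsilon(x)-\mathcal M_rF(\varepsilon x)\to0\qquad\text{as }\varepsilon\to0,
\]
uniformly in $x$. By Fatou's lemma, the bound of step 1 passes to these continuous averages. By density and monotone convergence, it holds for all $F\in L^p$ and all radii in $[s,ds]$. Now \eqref{eq:NT} gives $\|\mathcal M_*\|_{L^p\to L^{p,\infty}}\lesssim\mathsf L$.

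\smallskip\noindent{\bf 3) Large discrete radii.}
The radii $1\le n\le d^3$ form a window, and $M_0$ is the identity. For $n\ge d^3$ we use the comparison argument of \cite{BMSW}. Let $Q\coloneqq[-\frac12,\frac12)^d$, and let $F$ equal $f(x)$ on $x+Q$ for each $x\in\ZZ^d$. The set $B_n+Q$ contains the continuous ball of radius $n-d/2$. The set $B_n+Q-Q$ is contained in the continuous ball of radius $n+d\le(1+1/d)n$. The ratio of the volumes of the balls of radii $(1+1/d)n$ and $n-d/2$ is $O(1)$. Hence
\begin{equation}\label{eq:comp}
M_nf(x)\lesssim\mathcal M_{(1+1/d)n}F(x'),\qquad x'\in x+Q.
\end{equation}
Since $\|F\|_{L^p}=\|f\|_{\ell^p}$, step 2 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Repeat steps 2 and 3 with $p=1$, starting from the second assertion of Proposition~\ref{P:win}. In step 2, let $\varepsilon$ run through powers of $2$ and take $\Omega=\{2^j:j\in\ZZ\}$ in \eqref{eq:NT}. In step 3, the factor $1+1/d$ in \eqref{eq:comp} is removed by a dilation.
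\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The strong bounds follow from Theorem~\ref{T1} by Marcinkiewicz interpolation with the trivial bound on $\ell^\infty$. For the second assertion, apply Theorem~\ref{T1} with $p=1+1/\log K$. Then
\[
\|f/\lambda\|_p^p\le e\|f\|_1/\lambda,\qquad(\log(2+\log K))^p\lesssim\log\log K,
\]
and the stated inequality follows.
\end{proof}

\end{document}
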